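# The local Weinstein conjecture fails exactly on products of positive genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the local Weinstein conjecture of Hryniewicz and Le Calvez. There are $C^\infty$ Reeb flows on $S^3$, arbitrarily close to the Hopf flow, with a nonempty compact isolated invariant set that contains no closed orbit. Their conjecture for Hamiltonian surface diffeomorphisms fails as well. We also determine the isolating blocks that can carry such a set: they are exactly the products over surfaces of positive genus.

## 1. Introduction

By Taubes' proof of the Weinstein conjecture [T], every Reeb flow on a closed $3$-manifold has a closed orbit. A compact invariant set is *isolated* if it is the largest invariant subset of one of its neighborhoods. A closed manifold is isolated in itself, and Hryniewicz and Le Calvez proposed the following extension of Taubes' theorem.

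**Conjecture 1.1** ([HL, Conjectures 1.1 and 1.5]). *A nonempty compact isolated invariant set contains a periodic orbit in each of the following settings:*

*(a) smooth Reeb flows on $3$-manifolds;*

*(b) smooth Hamiltonian diffeomorphisms of surfaces.*

They proved (a) for smoothly embedded tori, using the index theorem of Le Calvez and Yoccoz [LY]. Related evidence comes from trapped orbits. Eliashberg and Hofer [EH] showed that a three-dimensional Reeb flow box without closed orbits traps no orbit. Colin, Ghiggini and Honda [CGH] extended this to products over planar surfaces. In higher dimensions the corresponding statement is false [GRZ].

We call a nonempty compact isolated invariant set without periodic orbits an *aperiodic isolated set*. In this paper we show that such sets exist.

**Theorem 1.2.** *Both parts of Conjecture 1.1 are false. More precisely:*

1. *The standard contact form on $S^3$ is a $C^\infty$-limit of contact forms whose Reeb flows have an aperiodic isolated set.*
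2. *Every cooriented contact structure on a $3$-manifold is defined by a contact form whose Reeb flow has an aperiodic isolated set.*
3. *On every symplectic surface, the identity is a $C^\infty$-limit of compactly supported Hamiltonian diffeomorphisms with an aperiodic isolated set.*

Every isolated invariant set sits in an *isolating block*, a compact neighborhood with an entrance surface and an exit surface (Definition 2.1). Our second result says for which blocks the conjecture is true.

**Theorem 1.3.** *A connected isolating block of an aperiodic isolated set of a Reeb flow is a product $S\times[0,1]$, where $S$ is a compact oriented surface with nonempty boundary and positive genus. Conversely, every such product occurs.*

We record two consequences. The first contains the theorem of [HL], and extends it to topologically embedded closed surfaces.

**Corollary 1.4.** *A compact isolated invariant set $\Lambda$ of a three-dimensional Reeb flow contains a closed orbit if its Conley index is nontrivial, or if $\check H^2(\Lambda;\mathbb Z/2)\neq0$.*

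The second answers [CGH, Question 6.2] in the negative.

**Corollary 1.5.** *For every $S$ as in Theorem 1.3, the product sutured manifold $S\times[0,1]$ has an adapted contact form with trapped orbits and no closed orbit.*

Our constructions resemble the *contact closure* of [CGH]. There a sutured manifold is enlarged by product pieces with explicit dynamics until its entrance and exit surfaces close up, and a *buffer zone* of invariant tori keeps the pieces apart. Here, adding product pieces turns an arbitrary block into a sutured contact manifold, and the isomorphism of [CGH] then leaves only products of positive genus. To realize genus one, we build the flow on the closed-up manifold $\mathbb T^2\times\mathbb R$, by nesting infinitely many buffer zones, and remove a product tube at the end. Floer homology is needed only for Theorem 1.3 and its corollaries.

The closest earlier constructions are the volume-preserving and Hamiltonian versions of Schweitzer's plug [S], due to G. Kuperberg [K] and to Ginzburg and Gürel [GG]. From them we take the idea of isolating an invariant set by sending flux through one of its gaps. Their vector fields are only $C^1$. They restrict to a Denjoy flow on a subset of a smooth torus, and Denjoy's theorem stands in the way of smoothing them. We replace that torus by a limit set obtained by successive approximation, in the spirit of [AK]. For the ideas of realizing a map as a renormalization of a map close to the identity, and of composing horizontal and vertical shears, see [BGH] and [BT].

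## 2. Isolating blocks and sutured manifolds

Here we collect the results that we quote. Maps and forms are $C^\infty$ unless stated otherwise, and $\mathbb T=\mathbb R/\mathbb Z$.

### 2.1. Reeb blocks

**Definition 2.1.** A *Reeb block* is a compact $3$-manifold with corners $N$, together with a contact form $\lambda$ and a decomposition $\partial N=R_-\cup V\cup R_+$, such that:

- the Reeb vector field points transversely inward along $R_-$ and transversely outward along $R_+$;
- $V\simeq\Gamma\times[0,1]$ is a union of orbit segments from $\Gamma=\partial R_-$ to $\partial R_+$.

We write $\operatorname{Inv}(N)$ for the union of the complete orbits contained in $N$, and call $N$ an *isolating block* for this set. The block is a *product* if $(N,R_-,R_+)\simeq(S\times[0,1],S\times\{0\},S\times\{1\})$.

Every compact isolated invariant set has an isolating block inside any prescribed neighborhood [CE, WY].

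### 2.2. Sutured contact manifolds

A Reeb block is a *sutured contact manifold*, and $\lambda$ is *adapted*, if it has the following form near $V$ (see [CGHH]). It is the product of a collar of $\Gamma$ in $R_-$ with an interval, and $\lambda=dt+\beta$, where $\beta$ is a $1$-form on the collar which is positive on $\Gamma$. It is *balanced* if $N$ and $R_\pm$ have no closed components and $\chi(R_-)=\chi(R_+)$.

**Theorem 2.2** ([CGH, Theorem 1.3, and Theorem 6.1 with its proof]). *Let $(N,\lambda)$ be a connected balanced sutured contact manifold.*

*(a) Over $\mathbb Z/2$ there is an isomorphism $ECH(N,\Gamma,\ker\lambda)\simeq SFH(-N,-\Gamma)$.*

*(b) Suppose there is no closed Reeb orbit. Then $N$ is irreducible. If $N$ is taut, it is a product $S\times[0,1]$. If moreover $S$ is planar, every orbit runs from $R_-$ to $R_+$.*

**Remark 2.3.** Tautness in (b) is automatic. Without closed orbits, $ECH$ is generated by the empty orbit set, so $SFH\neq0$ by (a). An irreducible balanced sutured manifold with nonzero $SFH$ is taut [J, Proposition 9.18].

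## 3. Proofs of Theorems 1.2 and 1.3

### 3.1. Reduction to sutured contact manifolds

**Lemma 3.1.** *Let $N$ be a connected Reeb block with $\partial N\ne\emptyset$. Let $S'$ be a compact oriented surface with $\partial S'=(-\Gamma)\sqcup\Gamma'$, each component of which meets both $\Gamma$ and $\Gamma'$. Then one can attach $S'\times[0,1]$ along $V$ to obtain a balanced sutured contact manifold $N'$ with $\operatorname{Inv}(N')=\operatorname{Inv}(N)$.*

*Proof.* Flowing a collar of $\Gamma$ in $R_-$ identifies a neighborhood of $V$ with $\{0\le t\le T\}$, where $T>0$ is the exit time. In these coordinates $\lambda=dt+\beta$, with $\beta=\lambda|_{R_-}$.

Extend $d\beta$ to an area form over $S'$. Since $H^2(S',\Gamma;\mathbb R)=0$, the form $\beta$ extends to a primitive of it. On a collar of $\Gamma'$ with oriented coordinates $(\tau,\phi)$, add $u(\tau)d\phi$ to $\beta$, where $u$ increases from $0$ to a large value. This makes $\beta$ positive on $\Gamma'$. Extend $T$ to a positive function which is constant near $\Gamma'$, and attach $(\{0\le t\le T\},dt+\beta)$. All the new orbits run from entrance to exit.

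The new entrance and exit surfaces carry exact area forms, so they have no closed components. By the Poincaré–Hopf theorem, both have Euler characteristic $\chi(N')$. ∎

**Lemma 3.2.** *A connected Reeb block $N$ without closed orbits is a product $S\times[0,1]$ with $\partial S\ne\emptyset$. If $S$ is planar, then $\operatorname{Inv}(N)=\emptyset$.*

*Proof.* We have $\partial N\neq\emptyset$ by [T]. Apply Lemma 3.1 with $S'=\Gamma\times[0,1]$, which does not change the diffeomorphism type of $(N,R_-,R_+)$. Then apply Theorem 2.2 and Remark 2.3. ∎

### 3.2. The closure

The simplest case not excluded by Lemma 3.2 is the product over a once-punctured torus. Filling in the puncture leads to
$$M=\mathbb T_s\times\mathbb T_x\times\mathbb R_y,\qquad B=\mathbb T^2\times[-1,1]\subset M.$$
For a function $K$ on $M$ we set
$$\omega_K=d(y\,dx-K\,ds),\qquad Z_K=K_y\partial_x-K_x\partial_y,\qquad X_K=\partial_s+Z_K.$$
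The vector field $X_K$ spans the kernel of $\omega_K$.

Let $J=[-\frac1{40},\frac1{40}]$. For $0<\ell\le\frac1{20}$, the parallelogram $\{|s|\le1,\ s-x/\ell\in J\}$ embeds in $\mathbb T^2$, and we denote its image by $D_\ell$. It lies in $\{|x|\le\frac1{10}\}$, and its interior meets every circle $\{s=\mathrm{const}\}$.

Our main technical result is the following. It is proved in Section 4.

**Theorem 3.3.** *Given $r\geq 1$ and $\varepsilon>0$, there are $\ell\in(0,\frac1{20}]$, a smooth function $K$ on $M$ with $\|K\|_{C^r(B)}<\varepsilon$, and a continuous function $F\colon M\to\mathbb R$ with the following properties, where $D=D_\ell$ and $C=F^{-1}(0)$.*

- **(K1)** *$K=\ell y$ on $D\times\mathbb R$. For $|y|\ge1$ we have $K=\ell y$ and $F=y$.*
- **(K2)** *$F$ is invariant under $X_K$ and is a smooth submersion on $M\setminus C$.*
- **(K3)** *Each line $\{p\}\times\mathbb R$ with $p\in D$ meets $C$ in exactly one point, and $F_y>0$ at its other points.*
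- **(K4)** *$C$ contains no closed orbit of $X_K$, and it contains an orbit disjoint from $U=\operatorname{int}(D)\times\mathbb R$.*

### 3.3. Adding flux

Let $K$ and $F$ be as in Theorem 3.3. Fix a smooth function $b\ge0$ on $\mathbb T^2$ with $\{b>0\}=\operatorname{int}(D)$.

**Lemma 3.4.** *There is a smooth function $a$ on $M$ such that, for every $\kappa>0$, the vector field*
$$X=X_K+\kappa\,(b\,\partial_y+Z_a)$$
*satisfies $dF(X)>0$ on $M\setminus C$. The union $\Lambda$ of the bounded orbits of $X$ is an aperiodic isolated set contained in $C\setminus U$.*

*Proof.* The map $F\colon M\setminus C\to\mathbb R\setminus\{0\}$ is a proper submersion. By (K1), its fibers are therefore tori isotopic to $\mathbb T^2\times\{0\}$. On such a torus $s$ is a submersion, because $X_K$ is tangent to the torus, and $s$ is surjective on $\pi_1$. Hence the fibers of $(s,F)$ on $M\setminus C$ are circles. By (K3), each of these circles meets $U$.

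Let $p\notin C\cup U$. Near the circle through $p$, choose coordinates $(s,F,\phi)$ with $\phi\in\mathbb T$, and choose a closed arc of this circle inside $U$. Consider $a_p=\chi(s,F)\,a_0(\phi)$, where $\chi\ge0$ is a bump function with small support which is positive at $p$. Then
$$dF(Z_{a_p})=\chi\,a_0'(\phi)\,(\phi_yF_x-\phi_xF_y),$$
and the last factor never vanishes. We may choose $a_0'$ to have the sign of this factor outside the arc. Then $dF(Z_{a_p})$ is positive at $p$, and nonnegative outside a compact subset of $U\setminus C$.

On that compact set, $dF(b\partial_y)=bF_y$ is bounded below by a positive constant. Countably many of the open sets $\{dF(Z_{a_p})>0\}$ cover $M\setminus(C\cup U)$. Let $a$ be the sum of the corresponding functions, with positive coefficients decreasing sufficiently fast. Then $a$ is smooth, $Z_a=0$ on $C$, and $dF(b\partial_y+Z_a)>0$ off $C$. Since $dF(X_K)=0$, the first assertion follows.

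An orbit of $X$ through a point with $F>0$ is now unbounded in forward time, and one through a point with $F<0$ is unbounded in backward time. Thus $\Lambda\subset C$. In particular $\Lambda$ is the largest invariant subset of $B$ and lies in the interior of $B$, so it is compact and isolated.

By (K1)–(K3), the set $C\cap U$ is the graph of a function which is constant along $\partial_s+\ell\partial_x$. On this graph $X=\partial_s+\ell\partial_x+\kappa b\,\partial_y$ with $b>0$. Hence an orbit of $X$ contained in $C$ avoids $U$. On $C\setminus U$ we have $X=X_K$. So $\Lambda$ is the union of the orbits of $X_K$ contained in $C\setminus U$, and (K4) finishes the proof. ∎

### 3.4. Proofs of the main results assuming Theorem 3.3

*Proof of Theorem 1.2.* Choose $\hat b$ with compact support in $\operatorname{int}(D)$ such that $\int\hat b\,dx=\int b\,dx$ for every $s$. Then $\hat b-b=Q_x$ for a smooth function $Q$ on $\mathbb T^2$. Set
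$$G=\chi(y)\,(K+\kappa a+\kappa Q),$$
where $\chi$ is a fixed cutoff, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. We have $X_G=X$ near $\Lambda$, so $\Lambda$ is an aperiodic isolated set of $X_G$. Choosing first $K$ and then $\kappa$ small, we can make $G$ as small as we like in any $C^r$ norm.

(1) Up to a constant factor, the standard form on the complement of a Hopf link in $S^3$ is $\lambda_0=ds+(\frac12+\frac y8)\,dx$, with $|y|<4$. For small $G$, the form $\lambda=\lambda_0-\frac18G\,ds$ is a contact form on $S^3$, and $d\lambda=\frac18\omega_G$ in these coordinates. Its Reeb vector field is therefore a positive multiple of $X_G$.

(2) By Gray stability, $\ker\lambda$ is diffeomorphic to the standard contact structure. A compact neighborhood of $\Lambda$ misses a point of $S^3$, so it has a contact embedding into any Darboux ball. Extend the transported form to a form defining the given contact structure.

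(3) After its area form is multiplied by a small constant, the annulus $\mathbb T_x\times(-2,2)$ embeds in any symplectic surface. Regard $G$, multiplied by the same constant, as a Hamiltonian with time $s$. Then $\Lambda\cap\{s=0\}$ is an aperiodic isolated set of its time-one map. ∎

*Proof of Theorem 1.3 and Corollary 1.5.* The first assertion of the theorem is Lemma 3.2.

For the converse, note that the vector field $X$ of Lemma 3.4 enters $B$ along $\{y=-1\}$ and exits along $\{y=1\}$. It preserves $ds\wedge dx\wedge dy$ and $B$ has finite volume, so some orbit crosses $B$. Remove a thin open flow tube around this orbit, and call the result $N$. Its entrance surface is a once-punctured torus. The tube has intersection number $\pm1$ with $\mathbb T^2\times\{0\}$, so $H^2(N;\mathbb R)=0$.

The closed form $\omega_{K+\kappa a}+\kappa b\,dx\wedge ds$ is nowhere zero and has kernel spanned by $X$. Let $\alpha$ be a primitive of it on $N$. Since $ds(X)=1$, the form $\alpha+c\,ds$ is positive on $X$ for large $c$. It is then a contact form whose Reeb vector field is a positive multiple of $X$. Thus $N$ is a Reeb block with $\operatorname{Inv}(N)=\Lambda$.

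Given $S$, let $S'$ be the complement in $S$ of an open once-punctured torus whose closure lies in $\operatorname{int}(S)$. Lemma 3.1 gives a sutured contact manifold with entrance surface $S$ and invariant set $\Lambda$. By Lemma 3.2 it is $S\times[0,1]$. ∎

*Proof of Corollary 1.4.* Suppose that $\Lambda$ contains no closed orbit. By Lemma 3.2, every isolating block $N$ of $\Lambda$ is a union of products over surfaces with boundary. So the Conley index $N/R_+$ is contractible, and $H^2(N;\mathbb Z/2)=0$. The blocks form a neighborhood basis of $\Lambda$, hence $\check H^2(\Lambda;\mathbb Z/2)=0$. ∎

## 4. Dynamics on the closure

### 4.1. The model and the inductive step

Let $I=[\frac14,\frac34]$. Fix $f\colon\mathbb T\to[0,1]$, equal to $1$ on $I$ and supported in $(\frac18,\frac78)$. Fix an even function $g\colon\mathbb R\to[0,1]$ which is nonincreasing on $[0,\infty)$, equal to $1$ on $[-\frac12,\frac12]$, and supported in $(-\frac34,\frac34)$. Our model is
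$$K_*(x,y)=\bigl(1-f(x)g(y)\bigr)\,y.$$
It vanishes on $I\times[-\frac12,\frac12]$. It equals $y$ for $|x|\le\frac18$, and also outside $B^\circ=\mathbb T^2\times[-\frac34,\frac34]$.

The next proposition says that a small perturbation of the model contains a new copy of the model. The copy is surrounded by invariant tori and meets the tube over $D_\ell$ in standard position.

**Proposition 4.1.** *Let $\ell\in(0,\frac1{20}]$, $r\ge1$ and $\varepsilon,L>0$. There are a function $K$ on $B$, numbers $\ell'\in(0,\frac1{20}]$ and $\mu\in(0,\frac12]$, an embedding $\iota\colon B\to\operatorname{int}(B^\circ)$, and a submersion $F\colon B\setminus\iota(B^\circ)\to[-1,1]\setminus\{0\}$, such that:*

- **(R1)** *$K-\ell K_*$ is supported in $\mathbb T\times\operatorname{supp}f\times\operatorname{supp}g$ and has $C^r$ norm less than $\varepsilon$.*
- **(R2)** *$\iota^*\omega_K$ is a nonzero constant multiple of $\omega_{\ell'K_*}$.*
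- **(R3)** *Every closed orbit of $X_K$ in $\iota(B)$ has period greater than $L$.*
- **(R4)** *$dF(X_K)=0$. On $B\setminus B^\circ$ we have $F=y$ and $F\circ\iota=\mu y$.*
- **(R5)** *Let $p\in D_\ell$. Along $\{p\}\times[-1,1]$ we have $F_y>0$ wherever $F$ is defined. This segment meets $\iota(B)$ in $\iota(\{p'\}\times[-1,1])$ for some $p'\in D_{\ell'}$, and $\iota(p',y)=(p,y_0+y_1y)$ with $0<y_1\le\frac12$.*

### 4.2. Proof of Theorem 3.3 assuming Proposition 4.1

Take $\ell_0=\ell$ small, let $\omega_0=\omega_{\ell K_*}$ on $M$, and let $\iota_0\colon B\to M$ be the inclusion. Suppose we have $\omega_n$ and $\iota_n$ with $\iota_n^*\omega_n=c_n\omega_{\ell_nK_*}$ for a constant $c_n\ne0$. Apply Proposition 4.1 to $\ell_n$, and call the output $K_{n+1},\ell_{n+1},\mu_{n+1},\iota,F_{n+1}$. Define
$$\alpha_n=-c_n(\iota_n)_*\bigl((K_{n+1}-\ell_nK_*)\,ds\bigr),\qquad\omega_{n+1}=\omega_n+d\alpha_n,\qquad\iota_{n+1}=\iota_n\circ\iota,$$
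where $\alpha_n$ is extended by zero. Write $B_n=\iota_n(B)$.

The embedding $\iota_n$ is fixed before $\alpha_n$ is chosen, so $\alpha_n$ can be made arbitrarily small in any $C^r$ norm. We arrange that $\alpha=\sum\alpha_n$ converges in $C^\infty$ and that all its partial sums are small. Then the forms $\omega_n$ and $\omega_\infty=\omega_0+d\alpha$ are nondegenerate on the slices $\{s=\mathrm{const}\}$. Their kernels are spanned by vector fields $X_n\to X_\infty$ on which $ds=1$.

By (R3), with $L$ large, we can ensure that $X_{n+1}$ has no closed orbit of period at most $n$ in $B_{n+1}$. This property is open, because $B_{n+1}$ is compact and periods are positive integers. We take the later forms $\alpha_{n+1},\alpha_{n+2},\dots$ so small that $X_\infty$ has it too. Each $B_n$ is invariant under $X_\infty$. Therefore $C=\bigcap B_n$ is a compact invariant set without closed orbits.

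Define $F=y$ on $M\setminus B^\circ$ and $F=0$ on $C$, and set
$$F=\mu_1\cdots\mu_n\,F_{n+1}\circ\iota_n^{-1}\quad\text{on } B_n\setminus\iota_{n+1}(B^\circ).$$
By (R4) these formulas agree on overlaps and define a submersion on $M\setminus C$. It is invariant under $X_\infty$, since $\omega_\infty=\omega_{n+1}$ outside $\iota_{n+1}(B^\circ)$. It is continuous at $C$, since $|F|\le2^{-n}$ on $B_n$.

Let $p\in D=D_\ell$. By (R5) and induction, the line $\{p\}\times\mathbb R$ meets $B_n$ in a segment of length at most $2^{1-n}$. This segment is the image under $\iota_n$ of a vertical segment over $D_{\ell_n}$, and $\iota_n$ is affine and increasing along it. This gives (K3). Together with (R1), it also shows that $\alpha=0$ on $D\times\mathbb R$.

The circle $\iota_n(\mathbb T\times\{\frac12\}\times\{0\})$ is an orbit of $X_n$, and by the last paragraph it avoids $D\times\mathbb R$. Any accumulation point of these circles lies in $C$, and its $X_\infty$-orbit avoids the open set $U$. This gives (K4) for $X_\infty$.

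It remains to put $\omega_\infty$ in the form $\omega_K$. For $u\in[0,1]$, let $W_u$ be the vector field tangent to the slices such that
$$i_{W_u}(\omega_0+u\,d\alpha)+\alpha=e_u\,ds$$
for some function $e_u$. Let $\Psi_u$ be the isotopy that $W_u$ generates. It preserves $s$, and
$$\tfrac{d}{du}\Psi_u^*(\omega_0+u\,d\alpha)=d\bigl((e_u\circ\Psi_u)\,ds\bigr).$$
Hence $\Psi_1^*\omega_\infty=\omega_K$, where $K=\ell K_*-\int_0^1e_u\circ\Psi_u\,du$. Wherever $\alpha$ vanishes we have $\Psi_1=\mathrm{id}$ and $K=\ell K_*$. So $K$ and $F\circ\Psi_1$ satisfy (K1)–(K4). Finally, $K|_B\to0$ in $C^\infty$ as $\ell\to0$ and $\alpha\to0$ in $C^\infty$. ∎

### 4.3. Squeezing by shears

We now begin the proof of Proposition 4.1. For a function $a$ on $\mathbb T_t\times\mathbb R_z$, let $\varphi_a$ be the time-one map of $a_z\partial_t-a_t\partial_z$. It is a horizontal shear if $a$ depends only on $z$, and a vertical shear if $a$ depends only on $t$. Fix an even cutoff $\chi\colon\mathbb R\to[0,1]$, equal to $1$ on $[-1,1]$, supported in $[-3,3]$, and with $|\chi'|\le1$.

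**Lemma 4.2.** *Fix $m\ge1$ and let $\rho=4\cdot320^{-m}$. For every $q\ge2$ there is a composition $h=\varphi_{a_{4m}}\circ\dots\circ\varphi_{a_1}$ with the following properties.*

- **(S1)** *For odd $j$, the function $a_j$ depends only on $z$, is supported in $[-3,3]$, is bounded independently of $q$, and has $C^r$ norm $O(q^r)$ for each $r$. For even $j$, it depends only on $t$, is independent of $q$, and satisfies $|a_j'|\le1$.*
- **(S2)** *$h=\mathrm{id}$ on $\{|z|\ge4\}$.*
- **(S3)** *For $t\in J$, the second coordinate of $h(t,z)$ has positive derivative in $z$. Where this coordinate lies in $[-\rho,\rho]$, we have $h(t,z)=(q^{-m}t,\ q^mz+z_0(t))$ for some $z_0(t)$.*

*Proof.* First let $m=1$. Choose an odd function $\vartheta$ with $0\le\vartheta'\le1$, such that $\vartheta(z)=z$ for $|z|\le\frac1{20}$ and $\vartheta'(z)=0$ for $|z|\ge\frac1{10}$. Put
$$\sigma_1(z)=(1-\tfrac1q)\,\vartheta(qz)\chi(z),\qquad\sigma_2(z)=(1-\tfrac1q)\,\vartheta(z)\chi(z).$$
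Then $|\sigma_i|\le\frac1{10}$ and $\sigma_i'\ge-\frac1{10}$. Choose an odd function $\nu\colon\mathbb T\to[-1,1]$ with $\nu(t)=t$ for $|t|\le\frac14$. Let $h_0$ be the result of applying, in this order, the shears
$$t\mapsto t+\sigma_1(z),\qquad z\mapsto z+\nu(t),\qquad t\mapsto t-\sigma_2(z),\qquad z\mapsto z-\nu(t).$$
Since $\sigma_1,\sigma_2,\nu$ are odd, these shears have Hamiltonians as in (S1). For $|z|\ge4$ the horizontal shears act trivially, which gives (S2).

For $t\in J$ the first coordinate stays in $[-\frac14,\frac14]$ throughout. Writing $u=z+t+\sigma_1(z)$, we get
$$h_0(t,z)=\bigl(t+\sigma_1(z)-\sigma_2(u),\ z+\sigma_2(u)\bigr).$$
The $z$-derivative of the second coordinate is $1+\sigma_2'(u)(1+\sigma_1'(z))$. If $|z|\le\frac12$, then $|u|\le1$ and $\sigma_2'(u)\ge0$, so it is at least $1$. If $|z|\ge\frac12$, then $|\sigma_1'(z)|\le\frac1{10}$, so it is at least $1-\frac{11}{100}$.

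If $|t+qz|\le\frac1{40}$, then $|qz|\le\frac1{20}$ and $u=t+qz$. The formula becomes
$$h_0(t,z)=(t/q,\ qz+t-t/q).$$
On this range the second coordinate covers $[-\frac1{80},\frac1{80}]$. This proves (S3) for $m=1$.

In general, let $h_i$ be the conjugate of $h_0$ by $(t,z)\mapsto(t,320^{-i}z)$. It is again a product of four shears. It is supported in $\{|z|\le\frac1{80}320^{-(i-1)}\}$, and in this band $h_{i-1}(\{t\}\times\mathbb R)$ is the vertical segment over $t/q\in J$. By induction, $h=h_{m-1}\circ\dots\circ h_0$ has the required properties. ∎

The exponent in (S1) does not depend on $m$, while the squeezing factor is $q^m$. This is what will make the perturbation small.

### 4.4. Construction of the Hamiltonian

We will make $K_y$ positive, and use $x$ as time and $E=K$ as a coordinate. If $y=\mathcal Y(s,x,E)$ is the inverse function, then $\omega_K=d(\mathcal Y\,dx-E\,ds)$, so the orbits satisfy
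$$\frac{ds}{dx}=\mathcal Y_E,\qquad\frac{dE}{dx}=-\mathcal Y_s.\tag{4.1}$$
We can thus prescribe the return map to $\{x=0\}$ by prescribing $\mathcal Y$. Horizontal shears will be placed where the motion in $x$ is very slow, and vertical shears where it is faster.

#### 4.4.1. Data independent of $q$

Given $\ell$ and $r$, set
$$p=2r+1,\qquad n=pr,\qquad m=r(p+n+1).$$
An index $j\in\{1,\dots,8m+1\}$ is *slow* if it is odd and different from $4m+1$. Choose disjoint closed intervals $I_1<\dots<I_{8m+1}$ in $\operatorname{int}(I)$, and functions $\gamma_j\geq 0$ of integral $1$ supported in $\operatorname{int}(I_j)$. For each slow $j$, choose the following.

- Functions $\beta_{j,1},\dots,\beta_{j,n}$ with values in $[0,1]$, supported in $\operatorname{int}(I_j)$ and with rational integrals. We require $\beta_{j,i}=1$ near $\operatorname{supp}\beta_{j,i+1}$, and $\beta_{j,n}=1$ near $\operatorname{supp}\gamma_j$.
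- Numbers $0<c_j<d_j\le\frac1{8n}$, such that the intervals $[c_j,d_j]$ are pairwise disjoint.
- An odd function $\theta_j$ with $0\le\theta_j'\le1$, such that $\theta_j'=1$ on $[-c_j,c_j]$ and $\theta_j'=0$ outside $[-d_j,d_j]$.

Finally, fix a cutoff $\chi_0\colon\mathbb R\to[0,1]$, equal to $1$ on $[-\frac18,\frac18]$ and supported in $(-\frac14,\frac14)$.

#### 4.4.2. Data depending on $q$

Let $q$ be a large multiple of the denominators of all the numbers $\int\beta_{j,i}$. From now on, all statements are for $q$ sufficiently large, and implied constants do not depend on $q$.

For $v\in[\frac12q^{-p},q^{-p}]$, put
$$w(x)=(1-f(x))\ell+f(x)v\ \ge v,\qquad T(x)=\int_0^x\frac{dx}{w}.$$
As $v$ runs over this interval, $T(1)$ varies by at least $q^p/2$. We fix $v$ such that $T(1)\in\mathbb Z$, and set
$$u_0=v,\qquad u_i=q^{-p-i}\ \ (1\le i\le n),\qquad\eta=u_n/q,\qquad\ell'=q^{-m}=\eta^r.$$

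Let $a_1,\dots,a_{4m}$, $h$ and $\rho$ be given by Lemma 4.2. Complete the list by
$$a_{4m+1}(t,z)=\ell'\rho\,K_*(t,z/\rho)\,\chi(z),\qquad a_{8m+2-j}=-a_j\quad(1\le j\le4m).$$
Then $a_j$ depends only on $z$ when $j$ is slow. Define $H=H_1+H_2$, where
$$H_1(x,E)=\sum_{j\text{ slow}}\ \sum_{i=1}^n\beta_{j,i}(x)\,\theta_j(E/u_i),$$
$$H_2(x,t,E)=\chi_0(E/v)\sum_{j=1}^{8m+1}\gamma_j(x)\,\eta\,a_j(t,E/\eta).$$
We have $|H|\le\frac18+O(\eta)<\frac14$, and $H=0$ for $x\notin I$. Finally, set
$$\mathcal Y(s,x,E)=E/v+H\bigl(x,s-T(x),E\bigr).$$

**Lemma 4.3.** *We have $\mathcal Y_E>0$. The function $k$ defined by $\mathcal Y(s,x,k(s,x,y))=y$ satisfies $\|k\|_{C^r(B)}=O(q^{-2})$.*

*Proof.* Fix a point $(s,x,E)$. Define its *depth* to be the largest $i\ge1$ such that $x\in\operatorname{supp}\beta_{j,i}$ and $|E|\le d_ju_i$ for some slow $j$, and to be $0$ if there is no such $i$. Near a point of depth $i$ we use the variable $e=E/u_i$. We claim that, at this point, the derivatives of $\mathcal Y$ in $(s,x,e)$ of orders $1$ to $r$ are $O(1)$, and that $\mathcal Y_e\ge\frac1{2q}$.

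Consider first $E/v+H_1$. The term $E/v$, and the terms $\beta_{j,i'}\theta_j(E/u_{i'})$ with $i'\le i$, have bounded derivatives because $u_i\le u_{i'}\le v$. The terms with $i'>i$ are locally equal to $\beta_{j,i'}(x)$ times a bounded constant.

All of these terms are nondecreasing in $e$. If $i\le1$, then $E/v$ has $e$-derivative at least $1/q$. If $i\ge2$, then $\beta_{j,i-1}(x)=1$ and $|E/u_{i-1}|\le d_j/q<c_j$. So the term with indices $(j,i-1)$ has $e$-derivative $1/q$.

Next we bound the derivatives of order at most $r$ of the terms of $H_2(x,s-T(x),E)$. Recall that $T'=1/v$ on $I$.

- If $j$ is slow, the $j$th term is supported at depth $n$, where $E/\eta=qe$. By (S1), its derivatives are $O(\eta q^{2r})$.
- If $j$ is even, the term is supported at depth $0$ and $a_j$ depends only on $t$. Its derivatives are $O(\eta v^{-r})=O(q^{-p-1})$.
- If $j=4m+1$, the term is supported at depth $0$. Each differentiation contributes a factor $O(1/\eta)$, so its derivatives are $O(\eta\,\ell'\eta^{-r})=O(\eta)$.

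All three bounds are $O(q^{-2})$, and the claim follows.

By implicit differentiation, a derivative of $e(s,x,y)$ of order $r'$, with $1\le r'\le r$, is a polynomial in the derivatives of $\mathcal Y$ divided by $\mathcal Y_e^{2r'-1}$. It is therefore $O(q^{2r-1})$. Since $k=u_ie$ and $u_i\le q^{-2r-1}$, the derivatives of $k$ are $O(q^{-2})$. Also $|k|\le2v$ on $B$. ∎

We define
$$K=\ell K_*+fg\,k=(1-fg)\,\ell y+fg\,k.$$
Lemma 4.3 gives (R1). Moreover,
$$K_y=(1-fg)\ell+fg\,k_y+fg'\,(k-\ell y)>0.$$
Indeed, the last term is nonnegative, because $|k|<\ell/2$ and $g'$ vanishes for $|y|\le\frac12$. Hence the annulus $\Sigma=\{x=0\}\subset B$ is a global cross-section of $X_K$. We give it the coordinates $(t,E)=(s,\ell y)$, and we also write $z=E/\eta$. Let $R\colon\Sigma\to\Sigma$ be the return map.

#### 4.4.3. The return map

For $|y|\le\frac12$, we have $K=w(x)y$ when $x\notin I$ and $K=k$ when $x\in I$. Since $w\ge v$ and $|H|<\frac14$, the region $\{|K|\le v/4\}$ lies in $\{|y|<\frac12\}$. In this region the inverse of $E=K$ is
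$$y=E/w(x)+H\bigl(x,s-T(x),E\bigr).$$
On $\{|K|\ge v/4\}$ we have $K_s=0$. So $K$ is conserved there, and $R$ preserves $E$ on $\{|E|\ge v/4\}$.

For $|E|\le v/4$, put $t=s-T(x)$. By (4.1), applied to the inverse just displayed, $(t,E)$ evolves under the Hamiltonian $H$ with time $x$. Since $T(1)\in\mathbb Z$, we obtain
$$R=(\varphi_{8m+1}S_{8m+1})\circ\dots\circ(\varphi_1S_1).\tag{4.2}$$
Here $\varphi_j$ is the time-one map of $\chi_0(E/v)\,\eta\,a_j(t,E/\eta)$. Along trajectories where the cutoff equals $1$, it is $\varphi_{a_j}$ in the coordinates $(t,z)$. The map $S_j$ is the identity if $j$ is not slow, and otherwise
$$S_j(t,E)=\Bigl(t+\sum_{i=1}^nq^{p+i}\,\theta_j'(E/u_i)\int\beta_{j,i}\,,\ E\Bigr).$$
By the choice of $q$, the sum is an integer unless $E$ lies in one of the *transition intervals* $\pm[c_ju_i,d_ju_i]$. Outside these intervals $S_j=\mathrm{id}$.

### 4.5. The buffer zone

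The transition intervals are pairwise disjoint, so the maps $S_j$ act one at a time. This is why $R$ is integrable at all intermediate energies.

**Lemma 4.4.** *On $\{|z|\le4\}$ we have $R=h^{-1}\circ\varphi_{a_{4m+1}}\circ h$. Moreover, there is a submersion $\Phi\colon\Sigma\to[-\ell,\ell]$ such that:*

1. *$\Phi=\eta\,(z\circ h)$ on $\{|z|\le4\}$, and $\Phi=E$ on $\{|E|\ge v/4\}$;*
2. *$\Phi_E>0$ and $\Phi\circ R=\Phi$ on $\{|z|\ge4\}$.*

*Proof.* Let $A=4m+6$. Each of the $4m$ maps $\varphi_j$ with $j$ even changes $E$ by at most $\eta$. The map $\varphi_{4m+1}$ changes it by at most $6\eta$, and the other factors of (4.2) preserve it. So $E$ changes by at most $A\eta$ along any part of the composition.

The transition intervals lie in $\{|E|\le v/32\}$. Their distances from one another and from $0$ are at least $c\,u_n=c\,q\eta$, for some $c\in(0,1)$ independent of $q$.

Suppose first that $E$ is farther than $A\eta$ from every transition interval. Then all the $S_j$ act trivially. Since $\varphi_{8m+2-j}=\varphi_j^{-1}$ for $j\le4m$, at such a point
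$$R=\hat h^{-1}\circ\varphi_{4m+1}\circ\hat h,\qquad\text{where }\hat h=\varphi_{4m}\circ\dots\circ\varphi_1.$$
On $\{|E|\le v/16\}$ we have $\hat h=h$. The map $\hat h$ sends all other points outside $\{|z|\le3\}$, which contains the support of $\varphi_{4m+1}$. Using (S2), we obtain the first assertion. We also see that $R$ fixes the point if $|z|\ge4$.

Now suppose that $E$ is within $A\eta$ of a transition interval $\Delta$, belonging to the index $j$. The point then stays within $2A\eta$ of $\Delta$. The only factors of (4.2) which can move it are $S_j$ and the vertical shears. The vertical shears commute and cancel in pairs. Hence $R=P^{-1}S_jP$ at this point, where
$$P(t,E)=(t,\ E+\eta\,G_\Delta(t)),\qquad|G_\Delta|\le A,$$
is the product of the vertical shears preceding $S_j$. Since $S_j$ preserves $E$, the map $R$ preserves $E+\eta G_\Delta(t)$ at this point.

Choose cutoffs $\zeta_\Delta(E)$ which equal $1$ within $2A\eta$ of $\Delta$, are supported within $cq\eta/3$ of $\Delta$, and satisfy $|\zeta_\Delta'|=O(1/(q\eta))$. Their supports are disjoint and lie in $\{5\eta<|E|<v/16\}$. On $\{|z|\ge4\}$ define
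$$\Phi=E+\eta\sum_\Delta\zeta_\Delta(E)\,G_\Delta(t).$$
Then $\Phi_E=1+O(1/q)>0$. The two cases above, together with the conservation of $E$ on $\{|E|\ge v/4\}$, show that $\Phi\circ R=\Phi$. By (S2), setting $\Phi=\eta\,(z\circ h)$ on $\{|z|\le4\}$ extends $\Phi$ to a smooth submersion. ∎

### 4.6. Completion of the proof of Proposition 4.1

Using the coordinates $(t,z)$ on $\Sigma$, define
$$\psi\colon\mathbb T\times[-1,1]\to\Sigma,\qquad\psi(x',y')=h^{-1}(x',\rho y').$$
By Lemma 4.4 and the definition of $a_{4m+1}$, the map $\psi$ conjugates the time-one map of $\ell'K_*$ to $R$.

We extend $\psi$ along the two flows. The point reached from $(0,x',y')$ by following $X_{\ell'K_*}$ for time $s'$ is sent to the point reached from $\psi(x',y')$ by following $X_K$ until $x$ has changed by $s'$. This defines an embedding $\iota$ of $B$ into $\{|K|\le v/4\}\subset\operatorname{int}(B^\circ)$. We have already proved (R1), and we now check the other properties.

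**(R2).** The closed forms $\iota^*\omega_K$ and $\omega_{\ell'K_*}$ both have kernel spanned by $X_{\ell'K_*}$. They are therefore determined by their restrictions to $\{s'=0\}$. Since $h$ preserves area, these restrictions are $-\eta\rho\,dy'\wedge dx'$ and $dy'\wedge dx'$.

**(R3).** A closed orbit in $\iota(B)$ crosses $\{x\in I\}$ inside $\{|y|<\frac12\}$. There $dx/ds=k_y=O(q^{-2})$, so its period exceeds $L$.

**(R4).** The function $a_{4m+1}$ depends only on $z$ for $|z|>\frac34\rho$. By Lemma 4.4, the function $\Phi$ is therefore $R$-invariant and nonzero on the complement of $\psi(\{|y'|\le\frac34\})$. Let $F$ be the $X_K$-invariant extension of $\Phi/\ell$ to $B\setminus\iota(B^\circ)$. On $B\setminus B^\circ$ we have $F=y$ and $F\circ\iota=\mu y$, with $\mu=\eta\rho/\ell\le\frac12$.

**(R5).** Let $(s,x)\in D_\ell$ and put $t=s-x/\ell\in J$. On $\{|x|\le\frac18\}$ we have $X_K=\partial_s+\ell\partial_x$. So $(s,x,y)$ is reached from the point $(t,E)=(t,\ell y)$ of $\Sigma$, and
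$$F(s,x,y)=\Phi(t,\ell y)/\ell.$$
Thus $F_y>0$, by Lemma 4.4 and (S3).

Again by (S3), the point $(s,x,y)$ lies in $\iota(B)$ exactly when
$$h(t,\ell y/\eta)=(\ell't,\ \rho y')\quad\text{for some }y'\in[-1,1].$$
In that case $y$ is an affine function of $y'$ with slope $\eta\rho\ell'/\ell\in(0,\frac12]$. Since $X_{\ell'K_*}=\partial_{s'}+\ell'\partial_{x'}$ on $\{|x'|\le\frac18\}$, we have $(s,x,y)=\iota(s',x',y')$, where
$$s'=x,\qquad x'=\ell'(t+x).$$
These satisfy $|s'|\le1$ and $s'-x'/\ell'=-t\in J$, so $(s',x')\in D_{\ell'}$.

This proves Proposition 4.1, and with it Theorem 3.3. ∎
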